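\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\e{\varepsilon}
\def\s{\sigma}
\def\om{\omega}
\def\sm{\setminus}
\def\seq{\subseteq}
\def\es{\emptyset}
\def\tc{t_{\rm cov}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The smallest cover time of a reversible Markov chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For large $n$, the random walk on the complete graph has the smallest expected cover time among all stationary reversible Markov chains on $n$ states. This settles a problem of Aldous and Fill for all but finitely many $n$. We also show that any such chain covers in $tn$ steps with probability at most $3\exp(-ne^{-t-O(\sqrt{t\log t})})$, which gives the optimal rate in a theorem of Dubroff and Kahn.
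\end{abstract}

\section{Introduction}

Let $P$ be the transition matrix of an irreducible reversible Markov chain on a set $V$ of $n\ge2$ vertices, with stationary distribution $\pi$. Equivalently, $P$ is the random walk on a connected graph with positive edge weights, loops allowed. Let $\tau$ be the number of steps needed to visit every vertex, and let $\tc=\max_v\E_v\tau$ be the cover time. For the simple random walk $P^*$ on the complete graph $K_n$, covering is the coupon collector problem, and $\tc=(n-1)h_{n-1}$, where $h_k=1+\frac12+\cdots+\frac1k$.

Many graphs are covered almost as quickly as $K_n$. The $n$-vertex hypercube has cover time $(1+o(1))n\log n$, by a theorem of Matthews \cite{Matt2}. Cooper, Frieze and Pegden \cite{CFP} showed that keeping its edges with probability $p$, above the connectivity threshold, multiplies this by $p\log_2(2p/(2p-1))$. For random $d$-regular graphs the factor is $(d-1)/(d-2)$, see Cooper and Frieze \cite{CFreg}. These factors approach one from above, which raises the question whether any graph, with any weights, beats the coupon collector. Aldous and Fill \cite[Chapter 6]{AF} pose as an open problem to prove that
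\begin{equation}\label{AF}
\E_\pi\tau\ge (n-1)h_{n-1}\qquad\text{for every reversible chain on $n$ states.}
\end{equation}
Aldous \cite{Al} proved a lower bound of order $n\log n$, and Feige \cite{Fe} obtained $(1-o(1))n\log n$ for unweighted graphs, from any start. The Gaussian free field estimates of Ding, Lee and Peres \cite{DLP} and Zhai \cite{Zh} hold for all reversible chains, but their error term has order $n\sqrt{\log n}$ even for $K_n$. We know of no earlier proof of a general lower bound $n\log n-O(n)$.

The same question can be asked about the lower tail of $\tau$. Benjamini conjectured that for each $t$ there is $\alpha(t)>0$ such that simple random walk covers a large $n$-vertex graph in $tn$ steps with probability at most $e^{-\alpha(t)n}$. Benjamini, Gurel-Gurevich and Morris \cite{BGM} proved this for bounded degrees, and Dubroff and Kahn \cite{DK} proved it in general, without determining the best $\alpha(t)$. For the coupon collector, $\alpha(t)\sim e^{-t}$ as $t\to\infty$.

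This paper shows that the complete graph is extremal in both problems.

\begin{theorem}\label{TH1}
There are absolute constants $n_0$ and $c>0$ such that every irreducible reversible chain on $n\ge n_0$ states satisfies
\begin{equation}\label{main}
\E_\pi\tau\ \ge\ (n-1)h_{n-1}+c\log n\sum_{x,y\in V}\big(P_{xy}-P^*_{xy}\big)^2 .
\end{equation}
In particular \eqref{AF} holds for $n\ge n_0$, with equality only if $P=P^*$.
\end{theorem}

\begin{theorem}\label{TH2}
There is an absolute constant $C$ such that for every irreducible reversible chain on $n$ states and every $t\ge2$,
\begin{equation}\label{tail}
\Pr_\pi(\tau\le tn)\le 3\exp\Big(-n\,e^{-t-C\sqrt{t\log t}}\Big).
\end{equation}
\end{theorem}

\noindent{\bf Remarks.}
For a connected simple graph on $n\ge n_0$ vertices, \eqref{main} gives
\[
\tc\ge (n-1)h_{n-1}+c\log n\sum_{v}\Big(\frac1{\deg(v)}-\frac1{n-1}\Big).
\]
Thus $K_n$ is the unique graph of minimum cover time. Random regular graphs show that the second term has the right order. The constant $n_0$ is very large, and we do not prove \eqref{AF} for $n<n_0$.

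In a simple graph $\pi_v\ge n^{-2}$, so \eqref{tail} holds from every start with $3n^2$ in place of $3$. This gives a short proof of the theorem of Dubroff and Kahn, and shows that the best rate is $\alpha(t)=e^{-(1+o(1))t}$. Also, for fixed $0<\gamma<1$, every graph satisfies
\[
\Pr_v(\tau\le \gamma n\log n)\le \exp\big(-n^{1-\gamma-o(1)}\big),
\]
which strengthens Feige's theorem and is attained by $K_n$.

The directed cycle shows that both theorems need reversibility. A path with rapidly increasing weights, started at its light end, shows that a weighted walk cannot be allowed an arbitrary start.

\paragraph{Notation.}
The chain starts from $\pi$ unless a subscript says otherwise. Logarithms are natural, and $h_0=0$. We write $A-x$ and $A+x$ for $A\sm\{x\}$ and $A\cup\{x\}$. Sums over $x,y$ are over ordered pairs. For a vector or matrix, $\|\cdot\|^2$ is the sum of the squares of the entries. The all-ones vector is $\one$, and $\succeq$ is the positive semidefinite order. Constants in $O(\cdot)$ are absolute.

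\section{Background to the proof of Theorem \ref{TH1}}

\subsection{Hitting times}

We measure time in units of $n-1$ steps. Let $T_x\ge0$ be the time of the first visit to $x$ in these units. Let $H(y,x)=\E_yT_x$, and let $\kappa(x,y)=H(x,y)+H(y,x)$ be the commute time, which is a metric. Put
\[
\Phi=\E\max_xT_x+\frac1n=\frac{\E_\pi\tau}{n-1}+\frac1n ,
\]
so that \eqref{AF} reads $\Phi\ge h_n$. Define
\[
L=(n-1)\diag(\pi)(I-P),\qquad N=L+n\pi\pi^{T},\qquad Y_{yx}=\E T_x+\frac1n-H(y,x).
\]
Conditioning on the first step gives $(LH(\cdot,x))_y=\pi_y$ for $y\ne x$. The entries of this vector sum to zero, so its entry at $x$ is $\pi_x-1$. As $\sum_y\pi_yY_{yx}=1/n$, it follows that $NY=I$. By reversibility $N$ is symmetric and positive semidefinite. Hence $Y=N^{-1}$ is symmetric and positive definite, and
\begin{equation}\label{HY}
\kappa(x,y)=Y_{xx}+Y_{yy}-2Y_{xy},\qquad H(y,x)=\tfrac12\big(\kappa(x,y)+Y_{xx}-Y_{yy}\big).
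\end{equation}
For the complete graph, $Y=I$.

\subsection{A second order Matthews bound}

The lower bound of Matthews \cite{Matt1} uses the minimum hitting time between vertices of a set. Our main tool replaces the minimum by the average, at the price of a quadratic penalty.

Let $W\seq V$. A vector $r$ and a symmetric matrix $e$ with zero diagonal, indexed by $W$, are {\em admissible} if for all distinct $x,y\in W$,
\[
Y_{xx}\ge r_x,\qquad \kappa(x,y)\ge r_x+r_y-2e_{xy}.
\]
Let $0<\e,\beta\le1/10$ and $0<\eta\le\e^4$. Suppose that $(r,e)$ is admissible on a disjoint union $W=W_0\cup W_1$, and that
\begin{align}
&|r_x-1|\le\eta,\quad \max_y|e_{xy}|\le\eta,\quad \sum_y|e_{xy}|\le16&&(x\in W_0),\label{W0}\\
&r_x=1+\beta,\quad e_{xy}=0\text{ for all }y&&(x\in W_1).\label{W1}
\end{align}
Put $M=1+\eta h_n$ and $K=M/\e^4$. For $A\seq W_0$ of size $k\ge1$ let
\[
\Psi(A)=\frac{h_k}{k}\sum_{x\in A}r_x-\lambda_k\sum_{x,y\in A}e_{xy},\qquad
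\Pi(A)=\frac Kk\sum_{x,y\in A}e_{xy}^2,
\]
where $\lambda_k=(h_k-1)/(k(k-1))$ for $k\ge2$, and $\lambda_0=\lambda_1=0$. Let $\Psi(\es)=\Pi(\es)=0$.

\begin{lemma}\label{M2}{\sc The second order Matthews bound}\\
There is an absolute constant $0<\e_0\le1/10$ such that, with $k=|W_0|$ and $j=|W_1|$, the following hold.
\begin{enumerate}[(a)]
\item If $\e\le\e_0$, then $\Phi\ge\Psi(W_0)-\Pi(W_0)$.
\item $\Phi\ge(1+\beta)h_j$.
\item If $\e\le\e_0\beta$, all $e_{xy}\ge0$, and $1\le j\le k$, then
$\Phi\ge\Psi(W_0)-\Pi(W_0)+\frac\beta2(j/k)^{1-\beta/4}$.
\end{enumerate}
\end{lemma}
The proof is in Section \ref{SecM2}.

\subsection{Properties of the chain used in the proof}

Let $V_1=\{x:n\pi_x\le2\}$, let $N_1$ be the principal submatrix of $N$ on $V_1$, and put
\[
E=I-N_1,\qquad Q=E+E^2/6.
\]
For $n\ge200$ there is a number $D$, with $0\le D\le27n$, such that the following hold.
\begin{enumerate}[P1.]
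\item {\sc Admissibility.} The pair $r_x=1+Q_{xx}$, $e_{xy}=Q_{xy}$ ($x\ne y$) is admissible on $V_1$.
\item {\sc Row sums.} $\sum_y|Q_{xy}|\le16$ for every $x\in V_1$.
\item {\sc Size.} $\|Q\|^2\le2D$ and $n-|V_1|\le D$.
\item {\sc Diagonal sum.} $\sum_xQ_{xx}\ge D/7$.
\item {\sc Off-diagonal sum.} $\sum_{x\ne y}Q_{xy}\le 21D$.
\item {\sc Distance from $K_n$.} $\|P-P^*\|^2=O(D)$.
\end{enumerate}
These are verified in Section \ref{SecP} of the Appendix.

\section{The expected cover time. Proof of Theorem \ref{TH1}}

\subsection{Proof outline}

A chain which differs from $P^*$ has larger hitting times on average. By P4 this is worth about $Dh_n/n$ in $\Phi$. Against this, the times $T_x$ are correlated, and correlations can reduce their maximum. Lemma \ref{M2}(a) bounds the loss by about $KD/n$, which is smaller than the gain when $\eta$ is small.

To apply the lemma we must discard the rows of $Q$ with a large entry. This is harmless unless much of the diagonal sum in P4 comes from vertices with large $Q_{xx}$. Such vertices are hard to hit, and parts (b) and (c) of the lemma turn them into a larger gain.

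We now give the details. By P6 it is enough to show that for large $n$ and an absolute constant $c_1>0$,
\begin{equation}\label{goal}
\Phi\ge h_n+c_1Dh_n/n .
\end{equation}
If $D=0$ then $P=P^*$, so assume $D>0$. For $\eta>0$ let $W(\eta)$ be the set of $x\in V_1$ with $|Q_{xy}|\le\eta$ for all $y\in V_1$, including $y=x$. By P3,
\begin{equation}\label{bad}
|V_1\sm W(\eta)|\le2D/\eta^2 .
\end{equation}
Fix $\eta_1=\e_0^4/200$ and $\beta=\eta_1^2/1000$. Call $x\in V_1$ {\em slow} if $Q_{xx}\ge2\beta$.

\subsection{At most $D/1000$ slow vertices}

Take $\e=\e_0$, $\eta=\eta_1$, $W_0=W(\eta_1)$ and $W_1=\es$, with $(r,e)$ from P1. By P2, P4 and \eqref{bad},
\[
\sum_{x\in W_0}Q_{xx}\ge\frac D7-\frac{16D}{1000}-2\beta\cdot\frac{2D}{\eta_1^2}\ge\frac D{10}.
\]
Each term is at most $\eta_1$, so $k=|W_0|\ge D$. Also $n-k=O(D)$, and so $h_n-h_k\le (n-k)/k=O(D/k)=O(1)$. By P2, P5 and \eqref{bad}, the sum of $e_{xy}$ over $W_0$ is at most $O(D)$. By P3, $\Pi(W_0)\le2KD/k$, and $2K=h_n/100+O(1)$. Lemma \ref{M2}(a) now gives, for large $n$,
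\[
\Phi\ge h_n+\frac Dk\Big(\frac{h_n}{10}-\frac{h_n}{100}-O(1)\Big)\ge h_n+\frac{Dh_n}{20n}.
\]

\subsection{More than $D/1000$ slow vertices}

Take $\e=\e_0\beta$, $\eta=\e^4$ and $W_0=W(\eta)$, which contains no slow vertex. By P2, each row of $Q$ has at most $16/\eta$ entries larger than $\eta$ in absolute value. We can therefore choose greedily a set $W_1$ of $j\ge1$ slow vertices, with $D=O(j)$, such that $|Q_{xy}|\le\eta$ for distinct $x,y\in W_1$.

On $W_0$ put $r_x=1+Q_{xx}$ and $e_{xy}=|Q_{xy}|$ for $x\ne y$, and on $W_1$ use \eqref{W1}. This pair is admissible by P1, because for $x\in W_1$ and $y\in W-x$,
\[
\kappa(x,y)\ge(1+2\beta)+r_y-2\eta\ge r_x+r_y .
\]
If $j\ge n^{1-\beta/2}$, then Lemma \ref{M2}(b) gives $\Phi\ge(1+\beta/4)h_n$ for large $n$, and \eqref{goal} follows from $D\le27n$.

Suppose $j<n^{1-\beta/2}$. Then $k=|W_0|=n-O(j)\ge n/2\ge j$. By P2, P4 and \eqref{bad} we have $\sum_{x\in W_0}Q_{xx}\ge-O(j)$ and $\sum_{x,y} e_{xy}\le16k$. Also $\Pi(W_0)=O(jh_n/n)$. Lemma \ref{M2}(c) gives
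\[
\Phi\ge h_n-O\Big(\frac{jh_n}{n}\Big)+\frac\beta2\,n^{\beta^2/8}\,\frac jn\ \ge\ h_n+\frac{jh_n}{n}
\]
for large $n$. As $D=O(j)$, this proves \eqref{goal} and Theorem \ref{TH1}. \qed

\section{The last two vertices. Proof of Lemma \ref{M2}}\label{SecM2}

We use induction on the set $A$ to be covered. Deleting a vertex from $A$ saves time only if that vertex was the last to be visited, and the saving depends on the second last vertex. In a minimal counterexample, deleting a few vertices cannot save much. We show that this forces the last two vertices to be close to a uniformly random pair, and that the average saving is then too large.

\subsection{Deleting vertices}

For distinct $x,y\in W$ put
\[
\theta_x=T_x+\frac1n-\frac{Y_{xx}-r_x}2,\qquad w_{xy}=\frac{\kappa(x,y)-r_x-r_y}2+e_{xy}\ \ge0 .
\]
For nonempty $A\seq W$ let $\ell(A)$ be the last vertex of $A$ to be visited, and let $F(A)=\E\,\theta_{\ell(A)}$. Let $F(\es)=0$. By admissibility $F(A)\le\Phi$.

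The shift in $\theta_x$ cancels the antisymmetric part of $H$ in \eqref{HY}. That this part is a difference of potentials is due to Coppersmith, Tetali and Winkler \cite{CTW}, and was used for cover times in \cite{Fe,KKLV}.

It is convenient to add a symbol $o$, regarded as visited before every vertex, with $e_{xo}=0$ and $w_{xo}=\E\theta_x-r_x=(Y_{xx}-r_x)/2\ge0$. Let $p_A(y,x)$ be the probability that $x$ is the last and $y$ the second last element of $A+o$ to be visited. Put
\[
p_A\{x,y\}=p_A(x,y)+p_A(y,x),\qquad \om_x(A)=\sum_yp_A(y,x)w_{xy}.
\]
For a set function $G$, and $x\in A$, $U\seq A$, write
\[
\nabla_xG(A)=G(A)-G(A-x),\qquad \partial_UG(A)=G(A)-G(A\sm U)-\sum_{x\in U}\nabla_xG(A).
\]
For $U=\{x,y\}$ this is $\partial_{xy}G(A)=\nabla_yG(A-x)-\nabla_yG(A)$. For $y\in A\sm U$,
\begin{equation}\label{tele}
\partial_{U+y}G(A)=\sum_{x\in U}\partial_{xy}G(A)+\partial_UG(A-y).
\end{equation}
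By iteration, $\partial_UG(A)$ is a sum of $\binom{|U|}2$ terms $\partial_{xx'}G(A')$, with $A\sm U\seq A'\sm\{x,x'\}$.

\begin{lemma}\label{del}
Let $A\seq W$, and let $x,y$ denote distinct vertices of $A$.
\begin{enumerate}[(a)]
\item $\nabla_xF(A)=\sum_zp_A(z,x)(r_x-e_{xz}+w_{xz})$. In particular $F$ is increasing.
\item Let $s_y=\max_{z\in A}|e_{yz}|$. There is $\om_{xy}$ with $0\le\om_{xy}\le\om_y(A-x)$ such that
\[
\big|\partial_{xy}F(A)-r_yp_A(y,x)-\om_{xy}+p_A(x,y)w_{xy}\big|\le2s_y\,p_A\{x,y\}.
\]
\item If $y\notin U$ and $U+y$ is a proper subset of $A$, then
\[
\sum_{x\in U}\partial_{xy}F(A)\le\partial_{U+y}F(A)+\tfrac1{10}\Pr(\text{the last two vertices of $A$ lie in }U+y).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $A=\{x\}$ this is the definition of $w_{xo}$. Otherwise, as in \cite{Matt1}, stop the chain when it has covered $A-x$. With probability $p_A(z,x)$ it is at $z$ and has not visited $x$. Given this, the expectation of $\theta_x-\theta_z$ is, by \eqref{HY},
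\begin{equation}\label{incr}
\tfrac12\big(\kappa(x,z)+r_x-r_z\big)=r_x-e_{xz}+w_{xz}.
\end{equation}

(b) For $z\ne x,y$ let $q_z=p_{A-x}(z,y)-p_A(z,y)$. This is the probability that $z$ is third last in $A+o$ and $x,y$ are the last two, in either order. So $q_z\ge0$ and $\sum_zq_z=p_A\{x,y\}$. By (a),
\[
\partial_{xy}F(A)=\sum_zq_z(r_y-e_{yz}+w_{yz})-p_A(x,y)(r_y-e_{xy}+w_{xy}).
\]
Take $\om_{xy}=\sum_zq_zw_{yz}$.

(c) On nonempty sets write $F=F^0+F^1$, where $F^1(A)=\frac12\E\, r_{\ell(A)}$. For $F^0$, the increment \eqref{incr} becomes $\kappa(x,z)/2$. Repeat the calculation in (b) for $F^0$, and average it with the version in which the two deleted vertices are exchanged. For $|A'|\ge3$ this gives
\[
\partial_{xx'}F^0(A')=\tfrac14\sum_zq_z\big(\kappa(z,x)+\kappa(z,x')-\kappa(x,x')\big)\ge0 .
\]
Hence $\partial_UF^0(A-y)\ge0$. Next, $\partial_UF^1(A-y)$ is the expectation of a variable which vanishes unless the last two vertices of $A-y$ lie in $U$. In that event the last two vertices of $A$ lie in $U+y$, and the variable is half the difference of two values of $r$, so is at least $-1/10$. Now apply \eqref{tele}.
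\end{proof}

We need the same differences for $\Psi$ and $\Pi$. For $A\seq W_0$ of size $k\ge2$, let $\bar r$ be the average of $r$ over $A$. With all sums over $A$, put
\[
\bar p=\frac1{k(k-1)},\qquad b_x=r_x-\bar r,\qquad \rho_x=\sum_ye_{xy},\qquad \s_x=\Big(\sum_ye_{xy}^2\Big)^{1/2},
\]
\[
b=\Big(\frac1k\sum_xb_x^2\Big)^{1/2},\qquad \s=\Big(\frac1k\sum_x\s_x^2\Big)^{1/2},\qquad m_x=|b_x|+\s_x+\s .
\]
The next lemma is a direct calculation, given in Section \ref{SecDiff}.

\begin{lemma}\label{diff}
Let $U\seq A$, with $|U|=2$ or $|U|\le k/2$. Then
\begin{enumerate}[(a)]
\item $\nabla_x\Psi(A)=O(M/k)$ and $\sum_x(\nabla_x\Psi(A)+\bar p\rho_x)/r_x\le1-b^2/2+O(b\s)$;
\item $\partial_{xy}\Psi(A)=\bar r\bar p+O\big(h_k(m_x+m_y)/k^2\big)$ and $\partial_U\Psi(A)=O(M|U|^2/k^2)$;
\item $\nabla_x\Pi(A)=K(2\s_x^2-\s^2)/(k-1)$ and $\partial_U\Pi(A)=O\big(\frac Kk\sum_{x\in U}(\s_x^2+\s^2)\big)$.
\end{enumerate}
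\end{lemma}

\subsection{The inductive step}

Fix $B\seq W_1$ and a real number $g$. For $A\seq W_0$ define
\[
S(A)=F(A\cup B)-\Psi(A)+\Pi(A)-g,\qquad R(A)=\sum_{x\in A}\big(S(A-x)+\om_x(A\cup B)\big).
\]
Here $S$ is the surplus in the inequality we want to prove.

\begin{lemma}\label{step}
There is an absolute constant $C_0$ with the following property. Let $\e\le1/C_0$, let $A\seq W_0$ have size $k\ge2$, and suppose that
\begin{enumerate}[(i)]
\item $S\ge0$ on all proper subsets of $A$;
\item $2kS(A)\le R(A)$;
\item either all $e_{xy}\ge0$, or $R(A-x)\le2kS(A-x)$ for all $x\in A$.
\end{enumerate}
Then $\Pr(\ell(A\cup B)\in B)\ge(1-C_0\e)\big(R(A)-kS(A)\big)$.
\end{lemma}

\begin{proof}
Let $G(A')=F(A'\cup B)$, so that $G=\Psi-\Pi+S+g$. Differences are taken at $A$, and $x,y$ range over distinct vertices of $A$. Write $p=p_{A\cup B}$, $\om_x=\om_x(A\cup B)$ and $p_x=\Pr(\ell(A\cup B)=x)$. Put
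\[
X=R(A)-kS(A),\qquad d_x=S(A-x)+|S(A)|+\om_x+\frac Kk(\s_x^2+\s^2),\qquad \Delta=\sum_xd_x .
\]
By (i) and (ii), $k|S(A)|\le X$ and $R(A)\le2X$. Therefore
\begin{equation}\label{Delta}
K\s^2\le\Delta\le3(X+K\s^2).
\end{equation}
By Lemma \ref{diff}(c), if $|U|=2$ or $2\le|U|\le k/2$ then
\begin{equation}\label{dU}
\partial_UG=\partial_U\Psi-S(A\sm U)+O\Big(\sum_{x\in U}d_x\Big).
\end{equation}

\medskip\noindent{\bf Step 1. The last vertex.}
By \eqref{W0}, $\s^2\le16\eta$, so $K\s^2\le16M$. Lemmas \ref{del}(a) and \ref{diff} give
\[
p_x/2+\om_x\le\nabla_xG\le O(M/k)+S(A)-S(A-x).
\]
Summing over $x$ shows that $X=O(M)$. So $|S(A)|=O(M/k)$, and hence
\begin{equation}\label{px}
p_x=O(M/k).
\end{equation}

\medskip\noindent{\bf Step 2. The last two vertices.}
Add the inequalities of Lemma \ref{del}(b) for $(x,y)$ and $(y,x)$ to get
\begin{equation}\label{pair0}
(1-5\eta)\,p\{x,y\}\le2\,\partial_{xy}G+w_{xy}\,p\{x,y\}.
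\end{equation}
The last term is at most $\om_x+\om_y$. By \eqref{dU} and Lemma \ref{diff}(b),
\begin{equation}\label{pair1}
p\{x,y\}=O\big(|\partial_{xy}\Psi|+d_x+d_y\big)=O\big(M/k^2+d_x+d_y\big).
\end{equation}
Insert the first of these bounds in the error term of Lemma \ref{del}(b), where $s_y\le\min\{1,\s_y\}$. Using \eqref{dU}, Lemma \ref{diff}(b) and $\bar r/r_y=1+O(|b_y|)$, we obtain
\begin{equation}\label{pair2}
p(y,x)-\bar p=-\frac{\nu_{xy}}{r_y}+O\Big(\frac{h_k}{k^2}(m_x+m_y)\Big)+O(d_x+d_y),
\end{equation}
where $\nu_{xy}=S(A-x-y)+\om_{xy}\ge0$.

\medskip\noindent{\bf Step 3. The effect of correlations.}
We claim that
\begin{equation}\label{loss}
\mathcal L:=\sum_{x,y}\frac{(p(y,x)-\bar p)\,e_{xy}}{r_x}\le O(b\s+\s^2+\e\Delta).
\end{equation}
By \eqref{pair2}, for a suitable absolute constant $C$ we have $\mathcal L\le2\sum(u^0_{xy}+u^-_{xy}+u^+_{xy})|e_{xy}|$, where
\[
u^0_{xy}=Ch_k(m_x+m_y)/k^2,\qquad u^-_{xy}=\min\{\bar p,\,2\nu_{xy}+C(d_x+d_y)\},
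\]
\[
u^+_{xy}=\min\{p(y,x),\,C(d_x+d_y)\}.
\]
If all $e_{xy}\ge0$, the terms $u^-$ may be omitted. As $\sum e_{xy}^2=k\s^2$, the Cauchy--Schwarz inequality gives
\[
\sum u^0_{xy}|e_{xy}|=O\big(h_kk^{-1/2}(b+\s)\s\big)=O(b\s+\s^2).
\]
Let $J=\lceil1/\e\rceil$. In the same way, by \eqref{Delta}, for any set of pairs,
\begin{equation}\label{CS}
\sum u_{xy}^2=O(J^2M\Delta/k)\quad\text{implies}\quad\sum u_{xy}|e_{xy}|=O\big(J\sqrt{M/K}\,\Delta\big)=O(\e\Delta).
\end{equation}
When the terms $u^-$ are present, (iii) gives $\sum\nu_{xy}\le\sum_xR(A-x)\le2k\Delta$. Then $\sum(u^-_{xy})^2\le\bar p\sum u^-_{xy}=O(\Delta/k)$, and \eqref{CS} applies.

It remains to treat $u^+$. Say that $y$ {\em dominates} $x$ if $d_y>J^2(d_x+M/k^2)$. If $y$ does not dominate $x$, then $u^+_{xy}=O(J^2(d_x+M/k^2))$. Also $\sum_yu^+_{xy}\le p_x$ and $\sum_{x,y}u^+_{xy}=O(k\Delta)$. By \eqref{px}, the sum of $(u^+_{xy})^2$ over these pairs is
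\[
O(J^2)\Big(\sum_xd_xp_x+\frac M{k^2}\,k\Delta\Big)=O(J^2M\Delta/k),
\]
and \eqref{CS} applies again.

Now fix $y$. We show that $p\{x,y\}=O(d_y/J)$ for all but at most $2J+1$ of the vertices $x$ dominated by $y$. We may assume that $y$ dominates more than $2J+1$ vertices, so that $k\ge2J+2$. Let $U$ consist of the $J$ of them with the largest values of $p\{x,y\}$. By \eqref{dU} and Lemma \ref{diff}(b), $\partial_{U+y}G\le O(d_y)$. By \eqref{pair1}, $p\{x,x'\}=O(d_y/J^2)$ for $x,x'\in U$. Lemma \ref{del}(c) therefore gives
\[
\sum_{x\in U}\partial_{xy}G\le O(d_y)+\frac1{10}\sum_{x\in U}p\{x,y\}.
\]
Moreover $\sum_{x\in U}w_{xy}\,p\{x,y\}\le\om_y+\sum_{x\in U}\om_x\le2d_y$. Summing \eqref{pair0} over $U$ now shows that $\sum_{x\in U}p\{x,y\}=O(d_y)$. By the choice of $U$, every other vertex $x$ dominated by $y$ has $p\{x,y\}=O(d_y/J)$.

For each exceptional $x$ we have $(u^+_{xy})^2=O(d_yp_x)=O(d_yM/k)$, so \eqref{CS} applies to the exceptional pairs. By the row sum bound in \eqref{W0}, the remaining pairs contribute $\sum_yO(d_y/J)=O(\e\Delta)$. This proves \eqref{loss}.

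\medskip\noindent{\bf Step 4. Summing the probabilities.}
By Lemma \ref{del}(a), $r_xp_x=\nabla_xG+\sum_yp(y,x)e_{xy}-\om_x$. Hence
\[
\sum_xp_x=\sum_x\frac{\nabla_x\Psi+\bar p\rho_x}{r_x}+\mathcal L-\sum_x\frac{\nabla_x\Pi+S(A-x)-S(A)+\om_x}{r_x}.
\]
The numerators in the last sum are $O(d_x)$, and they add up to $X+kK\s^2/(k-1)$. That sum is thus at least $X+K\s^2-O(\eta\Delta)$. By Lemma \ref{diff}(a) and \eqref{loss},
\[
\Pr(\ell(A\cup B)\in B)=1-\sum_xp_x\ge X+K\s^2+b^2/2-O(b\s+\s^2+\e\Delta).
\]
Here $b^2/2-O(b\s)\ge-O(\s^2)$, and $\s^2\le\Delta/K\le\e\Delta$. By \eqref{Delta} the right side is at least $(1-O(\e))(X+K\s^2)$, which proves the lemma.
\end{proof}

\subsection{Completing the induction}

Let $\e_0=\min\{1/10,\,1/(4C_0)\}$. We prove the three parts of Lemma \ref{M2}, with $F(W)$ in place of $\Phi$.

\paragraph{Part (a).}
Take $B=\es$ and $g=0$, so $S(\es)=0$. We prove by induction that $2|A|S(A)\ge R(A)\ge0$ for every nonempty $A\seq W_0$. For $A=\{x\}$ we have $S(A)=R(A)=w_{xo}\ge0$. A minimal counterexample $A$ satisfies the conditions of Lemma \ref{step}, and has $R(A)-|A|S(A)>0$. The lemma then gives $\Pr(\ell(A)\in\es)>0$, which is absurd. Thus
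\begin{equation}\label{parta}
F(A)\ge\Psi(A)-\Pi(A)\qquad\text{for all }A\seq W_0 .
\end{equation}

\paragraph{Part (b).}
For nonempty $A\seq W_1$, Lemma \ref{del}(a) gives $\sum_x\nabla_xF(A)\ge1+\beta$. So $F(A)\ge F(A-x)+(1+\beta)/|A|$ for some $x$, and $F(W_1)\ge(1+\beta)h_j$ by induction.

\paragraph{Part (c).}
Let $g_i=\beta/2$ for $0\le i\le j$, and $g_i=\frac\beta2(j/i)^{1-\beta/4}$ for $i\ge j$. We claim that
\[
F(A\cup W_1)\ge\Psi(A)-\Pi(A)+g_{|A|}\qquad\text{for all }A\seq W_0 .
\]
If $|A|\le j$ this follows from (b), as $\Psi(A)\le(1+\eta)h_j$. Let $A$ be a minimal counterexample, of size $i>j$, and let $q=\Pr(\ell(A\cup W_1)\in W_1)$. Add the vertices of $W_1$ to $A$ one at a time. Lemma \ref{del}(a) and \eqref{parta} give
\[
(1+\beta)q\le F(A\cup W_1)-F(A)<g_i .
\]
On the other hand, take $B=W_1$ and $g=g_{i-1}$ in Lemma \ref{step}. Then $S\ge0$ on proper subsets of $A$, and $S(A)<g_i-g_{i-1}<0$. So the lemma applies, and
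\[
q\ge(1-\beta/4)\,i\,(g_{i-1}-g_i)\ge(1-\beta/4)^2g_i .
\]
As $(1+\beta)(1-\beta/4)^2>1$, this is a contradiction. \qed

\section{The lower tail. Proof of Theorem \ref{TH2}}

\subsection{Proof outline and two Gaussian facts}

We couple the chain with a Gaussian field. Fast covering forces the field to be positive everywhere, and yet at most about $\sqrt{2t}$ at many vertices. Each such vertex had probability about $e^{-t}$ of being negative, and Gaussian concentration turns this into the bound \eqref{tail}.

The coupling is the second Ray--Knight theorem of Eisenbaum, Kaspi, Marcus, Rosen and Shi \cite{EKMRS}, with the information on signs due to Lupu \cite{Lu}. See \cite{LST} for this form on a finite network. Zhai \cite{Zh} used the same coupling to prove concentration of the cover time. Recall that the Gaussian free field of a network with root $o$ is the centred Gaussian vector whose covariance is the inverse of the Laplacian with the row and column of $o$ removed.

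\begin{lemma}\label{iso}{\sc The signed isomorphism theorem}\\
In a finite connected network, run a walk from $o$ which crosses each incident edge at rate equal to its conductance, until it has spent time $u>0$ at $o$. Let $l_x$ be the time spent at $x$. The walk can be coupled with two Gaussian free fields $\varphi,\varphi'$ so that $\varphi$ is independent of the walk,
\[
(\varphi'_x+\sqrt{2u})^2=\varphi_x^2+2l_x\qquad\text{for all }x\ne o,
\]
and $\varphi'_x+\sqrt{2u}>0$ whenever $l_x>0$.
\end{lemma}

We also use Gaussian concentration, see \cite{BLM}. Let $\psi$ be a Gaussian vector whose covariance has eigenvalues at most $v$, and let $f$ be $1$-Lipschitz. Then $f(\psi)$ has variance at most $v$, and it deviates from its mean by at least $s$ in a given direction with probability at most $e^{-s^2/2v}$. Write $\psi_-$ for the vector of negative parts, and take $f(\psi)=\|\psi_-\|$. This gives
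\begin{equation}\label{wall}
\Pr(\psi_x\ge0\text{ for all }x)\le\exp\Big(-\frac{(\E\|\psi_-\|)^2}{2v}\Big)\le\exp\Big(\frac12-\frac{\E\|\psi_-\|^2}{2v}\Big).
\end{equation}

\subsection{The coupling}

Let $p=\Pr_\pi(\tau\le tn)$. This increases with $t$, so by enlarging $C$ we may assume that $t$ exceeds any given constant. Put $\delta=e^{-t-10\sqrt{t\log t}}$. We may assume that $\delta n\ge1$, as otherwise \eqref{tail} is trivial, and we show that $p\le e^{-\delta n}$.

Give the pair $x\ne y$ conductance $n\pi_xP_{xy}$, and join each $x$ to a new root $o$ with conductance $\delta n\pi_x$. Apply Lemma \ref{iso} with $u=1/(\delta n)$, and put
\[
Z_x=n\pi_xl_x,\qquad \xi_x=\sqrt{n\pi_x}\,\varphi_x,\qquad \psi_x=\sqrt{n\pi_x}\,(\varphi'_x+\sqrt{2u}).
\]
Then $\psi_x^2=\xi_x^2+2Z_x$. Both $\xi$ and $\psi$ have covariance
\[
\Gamma=\big((1+\delta)I-\widehat P\big)^{-1},\qquad\text{where }\widehat P_{xy}=\sqrt{\pi_x/\pi_y}\,P_{xy}.
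\]
The matrix $\widehat P$ is symmetric with eigenvalues in $[-1,1]$. The mean $\mu$ of $\psi$ has $\|\mu\|^2=2/\delta$.

The number of excursions from $o$ is Poisson with mean one. Multiply the time spent at each $x$ by $n\pi_x$. Each excursion then becomes a copy of our chain, started from $\pi$, taking steps at rate one and killed at rate $\delta$. The variable $Z_x$ is their total time at $x$. Let $\mathcal C$ be the event that all $Z_x>0$ and $\sum_xZ_x\le(t+2)n$. It occurs if there is exactly one excursion, this covers $V$ by time $(t+1)n$, and it is killed between times $(t+1)n$ and $(t+2)n$. By Chebyshev's inequality, the first $\lfloor tn\rfloor$ steps take time at most $(t+1)n$ with probability at least $1-t/n\ge1/2$. Thus
\begin{equation}\label{PC}
\Pr(\mathcal C)\ge e^{-1}\,\frac p2\,e^{-\delta(t+1)n}\big(1-e^{-\delta n}\big)\ge p\,e^{-2\delta tn}.
\end{equation}
On $\mathcal C$ we have $\psi>0$. We show below that $\Pr(\mathcal C)\le t^3e^{-10\delta tn}$. With \eqref{PC} this gives $p\le e^{-\delta n}$, as required.

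\subsection{Upper bound on $\Pr(\mathcal C)$}

\paragraph{Case where $\tr\Gamma\ge100tn$.}
Since $\|(\psi-\mu)_-\|\le\|\psi_-\|+\|\mu\|$,
\[
\E\|\psi_-\|^2\ge\tfrac14\tr\Gamma-\|\mu\|^2\ge25tn-2/\delta .
\]
By \eqref{wall} with $v=1/\delta$, we have $\Pr(\mathcal C)\le e^{-10\delta tn}$.

\paragraph{Case where $\tr\Gamma<100tn$.}
On $\mathcal C$, at least $n/(t+3)$ vertices have $Z_x\le t+3$. At most $n/(4t)$ vertices have $\Gamma_{xx}>400t^2$, and each of the others has $\Pr(|\xi_x|\le1)\ge1/(30t)$. Put $s=\sqrt{2t+7}$ and $m=n/t^3$. As $\xi$ is independent of $Z$, the expected number of $x$ with $\psi_x\le s$, given $\mathcal C$, is at least $n/(60t^2)$. This number is never more than $n$. Hence
\[
\Pr(\mathcal B)\ge t^{-3}\,\Pr(\mathcal C),\qquad\text{where }\mathcal B=\{\psi\ge0,\text{ and }\psi_x\le s\text{ for at least $2m$ vertices}\}.
\]
Let $\Sigma=(I+\widehat P)/(1+\delta)^2$. For $|\lambda|\le1$ we have $(1+\lambda)(1+\delta-\lambda)\le(1+\delta)^2$, so $\Gamma\succeq\Sigma\succeq0$. We may therefore write $\psi=y+\zeta$, where $y$ and $\zeta$ are independent Gaussian vectors and $\zeta$ is centred with covariance $\Sigma$. The eigenvalues of $\Sigma$ are at most $2$, and $\Sigma_{xx}\ge(1+\delta)^{-2}$. Let $a=5\sqrt{\log t}$, and condition on $y$.

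Suppose at least $m$ vertices have $y_x\le s+a+1$. Then
\[
\E\big(\|\psi_-\|^2\mid y\big)\ge m\min_x\Pr(\zeta_x\le-s-a-2)\ge n\,e^{-t-9\sqrt{t\log t}},
\]
and \eqref{wall} with $v=2$ gives $\Pr(\mathcal B\mid y)\le e^{-10\delta tn}$.

Otherwise $\mathcal B$ requires that $\zeta_x\le-a-1$ for at least $m$ vertices, so that $f=\|(\zeta+a\one)_-\|$ is at least $\sqrt m$. But $\E f^2\le4ne^{-a^2/4}\le m/4$. By concentration, $\Pr(\mathcal B\mid y)\le e^{-m/16}\le e^{-10\delta tn}$.

Thus $\Pr(\mathcal C)\le t^3e^{-10\delta tn}$, and Theorem \ref{TH2} follows. \qed

\section{Appendix: Matrix estimates and finite differences}

\subsection{Properties P1--P6}\label{SecP}

Let $a_x=n\pi_x$ and $\ell_x=(n-1)\pi_xP_{xx}$, and define
\[
\Lambda=\sum_{x\notin V_1}(a_x-1)=\sum_{x\in V_1}(1-a_x),\qquad D=\|E\|^2+\Lambda+\sum_{x\in V_1}\ell_x .
\]
Note that $n-|V_1|\le\Lambda$ and $\sum_{x\notin V_1}a_x\le2\Lambda$. Row $x$ of $N$ has sum $a_x$, and absolute sum at most $3a_x$. So the eigenvalues of $N_1$ lie in $(0,6]$, and the absolute row sums of $E$ are at most $7$. This gives P2, P3 and $D\le27n$.

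\paragraph{P1.}
For $0<\lambda\le6$,
\[
\frac1\lambda=1+(1-\lambda)+\frac{(1-\lambda)^2}{\lambda}\ge1+(1-\lambda)+\frac{(1-\lambda)^2}6 .
\]
By the Schur complement formula, the principal submatrix $Y_1$ of $Y$ on $V_1$ satisfies $Y_1\succeq N_1^{-1}\succeq I+Q$. Apply this to the standard basis vectors and their differences, and use \eqref{HY}.

\paragraph{P4.}
For $x\in V_1$ we have $\ell_x\le2$, and
\[
E_{xx}=(1-a_x)\Big(1+\frac{a_x}n\Big)+\ell_x=(1-a_x)\Big(1+\frac1n\Big)-\frac{(1-a_x)^2}n+\ell_x .
\]
The first expression gives $|1-a_x|\le|E_{xx}|+\ell_x$, and so
\begin{equation}\label{deg}
\sum_{x\in V_1}(1-a_x)^2\le4D .
\end{equation}
The second gives $\tr Q\ge\Lambda+\sum_{x\in V_1}\ell_x-4D/n+\|E\|^2/6\ge D/7$.

\paragraph{P5.}
We have $(E\one)_x=1-a_x+f_x$, where $f_x=\sum_{y\notin V_1}N_{xy}$. Here $|f_x|\le6$ and $\sum_{x\in V_1}|f_x|\le3\sum_{y\notin V_1}a_y\le6\Lambda$. By \eqref{deg},
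\[
\one^TQ\one=\one^TE\one+\|E\one\|^2/6\le7\Lambda+(8D+72\Lambda)/6\le21D.
\]
As $\tr Q\ge0$, this proves P5.

\paragraph{P6.}
Each row contributes at most $2$ to $\|P-P^*\|^2$, and by \eqref{deg} only $O(D)$ rows have $a_x\notin[1/2,2]$. Consider the other rows, where $(n-1)\pi_x\ge1/3$. For $y\in V_1-x$,
\[
P_{xy}-\frac1{n-1}=\frac{E_{xy}}{(n-1)\pi_x}+\frac{a_y-1}{n-1},
\]
and these entries contribute $O(D)$. So do the diagonal entries, as $P_{xx}\le3\ell_x$. Finally $\sum_xa_xP_{xy}=a_y$, so a column $y\notin V_1$ contributes at most $2a_y+1$, and these columns total $O(\Lambda)$. \qed

\subsection{Differences of $\Psi$ and $\Pi$. Proof of Lemma \ref{diff}}\label{SecDiff}

Let $\rho=\sum_x\rho_x$, $\mu_i=h_i/i$ for $i\ge1$, and $\mu_0=0$. For $U\seq A$ and $i=k-|U|$,
\begin{equation}\label{PsiU}
\Psi(A\sm U)=h_i\bar r-\mu_i\sum_{x\in U}b_x-\lambda_i\Big(\rho-2\sum_{x\in U}\rho_x+\sum_{x,y\in U}e_{xy}\Big).
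\end{equation}
The sequence $\lambda_k$ is $O(h_k/k^2)$, and its first and second differences are $O(h_k/k^3)$ and $O(h_k/k^4)$. The first differences of $\mu_k$ are $O(h_k/k^2)$.

(a) By \eqref{PsiU},
\[
\nabla_x\Psi(A)=\frac{r_x}k+\Big(\mu_{k-1}-\frac1k\Big)b_x-\gamma_x,\qquad \gamma_x=(\lambda_k-\lambda_{k-1})\rho+2\lambda_{k-1}\rho_x .
\]
This is $O(M/k)$, because $|b_x|\le2\eta$ and $|e_{xy}|\le\eta$. As $\sum b_x=0$ and $k\mu_{k-1}\ge2$,
\[
\sum_x\frac1{r_x}\Big(\frac{r_x}k+\Big(\mu_{k-1}-\frac1k\Big)b_x\Big)=1-\Big(\mu_{k-1}-\frac1k\Big)\sum_x\frac{b_x^2}{r_x\bar r}\le1-\frac{b^2}2 .
\]
Next, $\sum_x\gamma_x=(k\lambda_k-(k-2)\lambda_{k-1})\rho=\bar p\rho$. Using $|\rho_x|\le k^{1/2}\s_x$ and $|\rho|\le k^{3/2}\s$,
\[
\sum_x\frac{\bar p\rho_x-\gamma_x}{r_x}=\sum_x\Big(\frac1{r_x}-\frac1{\bar r}\Big)(\bar p\rho_x-\gamma_x)=O\Big(\frac{h_k}{k^{3/2}}\Big)\sum_x|b_x|(\s_x+\s)=O(b\s).
\]

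(b) Since $2h_{k-1}-h_k-h_{k-2}=\bar p$, equation \eqref{PsiU} gives
\[
\partial_{xy}\Psi(A)=\bar r\bar p+O\Big(\frac{h_k}{k^2}\Big)\Big(|b_x|+|b_y|+|e_{xy}|+\frac{|\rho_x|+|\rho_y|}k+\frac{|\rho|}{k^2}\Big).
\]
The last bracket is both $O(m_x+m_y)$ and $O(\eta)$. This proves the first claim, and shows that $\partial_{xy}\Psi(A)=O(M/k^2)$. For $|U|\le k/2$, the quantity $\partial_U\Psi(A)$ is a sum of $\binom{|U|}2$ such terms, taken at sets of size at least $k/2$.

(c) The first claim follows from $\Pi(A-x)=K(k\s^2-2\s_x^2)/(k-1)$. For the sets $U$ under consideration,
\[
-\frac{3K}k\,|U|\,\s^2\le\Pi(A)-\Pi(A\sm U)\le\frac{2K}k\sum_{x\in U}\s_x^2 ,
\]
and together with the first claim this gives the second. \qed

\end{document}
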